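\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\title{The $\Lambda(q)$ inequality and the dimension of a spectral set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a set $A$ of $m$ characters of a compact Abelian group, let $\Lambda_q(A)$ be its $\Lambda(q)$ constant, and let $M_A(d)$ be the largest size of a subset of $A$ of additive dimension at most $d$. We prove, with no hypothesis on $A$, that
\[
c\,M_A(q/\log 2q)\ \le\ \Lambda_q(A)^2\ \le\ L\,M_A(Lq),\qquad q\ge2,
\]
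where $L=m^{o(1)}$. Up to the factor $L$, this is an arithmetic description of the growth of $\Lambda(q)$ constants.

We then show that $p$-Sidon sets, for every $p<2$, satisfy the $\Lambda(q)$ inequalities up to a power of $\log m$, with the optimal exponent of $q$. The classical estimate loses a power of $m$. Consequences include an inverse theorem for additive energy that is effective down to the threshold $m^{2+o(1)}$.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{The inequality}
Let $\Gamma$ be a discrete Abelian group, written additively, and let $G$ be its dual, with normalized Haar measure. A finitely supported function $a$ on $\Gamma$ determines the polynomial
\[
\check a(u)=\sum_{x\in\Gamma}a(x)\,x(u),\qquad u\in G.
\]
Norms of $a$ are $l^p$-norms, and norms of $\check a$ are $L^q$-norms. For finite nonempty $A\subset\Gamma$ and $q\ge2$, put
\[
\Lambda_q(A):=\sup\{\|\check a\|_q:\ \operatorname{supp}a\subset A,\ \|a\|_2=1\}.
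\]
This number increases with $q$, and lies between $1$ and $|A|^{1/2}$. A set $E$ is a $\Lambda(q)$ set if $\Lambda_q(A)$ is bounded over its finite subsets.

For Rademacher characters, $\Lambda_q\le\sqrt q$ is the Khintchine inequality. For Walsh characters of order $k$, $\Lambda_q\le q^{k/2}$ is Bonami's inequality \cite{Bon}. These spectral sets, and the fractional Cartesian products between them, are the setting of Blei's work on the Grothendieck inequality \cite{B14}. Among Walsh characters of a fixed order, one number, the combinatorial dimension, governs both interpolation properties and the growth of moments; see \cite[\S11]{B14}, \cite[Ch.~XIII]{B01} and \cite{BJ}. The proofs there depend on having coordinates. Here we ask what remains true for an arbitrary spectral set.

\subsection{Dimension}
A set $Y\subset\Gamma$ is \emph{dissociated} if no nontrivial combination of its elements with coefficients in $\{0,\pm1\}$ vanishes. The \emph{dimension} $\dim B$ of a set $B$ is the largest size of a dissociated subset of $B$. In a dyadic group it is the linear rank. The \emph{growth function} of $A$ is
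\[
M_A(d):=\sup\{|B|:\ B\subset A,\ \dim B\le d\},\qquad d\ge1.
\]
A large subset of small dimension forces $\Lambda_q(A)$ to be large (Lemma \ref{lower}).

\begin{question}\label{Q1}
Is this the only reason for $\Lambda_q(A)$ to be large?
\end{question}

For linear growth the answer is affirmative. By theorems of Rudin \cite{Ru} and Pisier \cite{Pi}, the conditions $M_E(d)=O(d)$ and $\Lambda_q=O(\sqrt q)$ are both equivalent to $E$ being a Sidon set.

The next case is polynomial growth. Let $1\le p<2$. A set $E$ is $p$-\emph{Sidon} if $\|a\|_p\le C\|\check a\|_\infty$ whenever $a$ is supported in $E$. Fractional Cartesian products of dimension $\alpha$ are the basic examples, with $p=2\alpha/(\alpha+1)$. Rodr\'iguez-Piazza \cite{RP} proved that every $p$-Sidon set satisfies, for some $K$,
\begin{equation}\label{growth}
M_E(d)\le Kd^{\alpha},\qquad d\ge1,
\end{equation}
with $\alpha=p/(2-p)$. Indeed, \eqref{growth} characterizes the formally larger class of $p$-Rider sets; see also \cite{LR}. The following question is as old as the subject \cite{BP,ER}.

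\begin{question}\label{Q2}
Is every $p$-Sidon set a $\Lambda(q)$ set?
\end{question}

The classical estimate \cite{BP,ER} gives $\Lambda_q(A)\le C\sqrt q\;m^{1-1/p}$ for a subset $A$ with $m$ elements. As $p\to2$, this approaches the trivial bound.

\subsection{Two theorems}
Our first theorem answers Question \ref{Q1} up to a subpolynomial factor. Throughout, $m\ge3$ and
\[
L=L(m):=\exp\big(C(\log m)^{2/3}\big),
\]
where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{TA}
Let $A$ be a nonempty set of at most $m$ elements of a discrete Abelian group. Then for every $q\ge2$,
\[
c\,M_A\Big(\frac q{\log 2q}\Big)\ \le\ \Lambda_q(A)^2\ \le\ L\cdot M_A(Lq),
\]
where $c>0$ is an absolute constant.
\end{theorem}

Under polynomial growth, the loss becomes a power of a logarithm.

\begin{theorem}\label{TB}
Suppose that $E$ satisfies \eqref{growth} with $\alpha\ge1$; for example, let $E$ be $p$-Sidon and $\alpha=p/(2-p)$. For every $\beta>\alpha/2$ there is $C=C(K,\alpha,\beta)$ such that
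\begin{equation}\label{main}
\Lambda_q(A)\le C\,q^{\beta}(\log m)^{C},\qquad q\ge2,
\end{equation}
for all $A\subset E$ with $|A|\le m$.
\end{theorem}

The threshold $\alpha/2$ is optimal (Corollary \ref{index}). We do not remove the logarithm in \eqref{main}, so Question \ref{Q2} is answered only up to that factor.

\subsection{Earlier work, and the method}
Besides the results above, the closest work that we know of lies in additive combinatorics. It includes the lemmas of Chang \cite{Ch} and Bloom \cite{Bl} on large spectra, the theorem of Schoen and Shkredov \cite{SS} on energy and dimension, and the structure theorem of Bateman and Katz \cite{BK}. We compare these with our results in \S\ref{cons}.

Our proofs concern a random solution of $x_1+\dots+x_n=0$ in $A$. Two copies of it can be glued along a small set $J$ of coordinates, giving a longer solution. If $\Lambda_{2n}$ is not much larger than $\Lambda_n$, then the coordinates in $J$ must remain very uncertain when all the others are known. Because $J$ is small, these coordinates are also nearly independent. Nearly independent elements with a fixed sum can only come from a set of small dimension, and this gives Theorem \ref{TA}. For Theorem \ref{TB}, we hide these coordinates in a long sum of independent elements. This reduces a problem about $m$ characters to one about $\sqrt m$ characters, at a bounded cost.

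Several of the devices are borrowed. The passage between norms and entropies is the duality of \cite{CC}. Conditionally independent copies are standard in entropic sumset theory \cite{Ta}. Conditioning on a long independent sum comes from the entropy theory of random walks \cite{KV}. The second-moment step in Lemma \ref{noise} is the usual comparison of a planted sample with an independent one, as in \cite{MNSZ}.

\section{\bf Tools}

In \S\S2--4, the letter $C$ denotes absolute constants.

\subsection{Dissociated sets}
We use Rudin's inequality \cite{Ru}, \cite[Ch.~4]{TV}: if $a$ is supported in a dissociated set, then $\|\check a\|_q\le C\sqrt q\,\|a\|_2$ for all $q\ge2$.

\begin{lemma}\label{greedy}
If $b\ge0$ is supported in a finite set $A$, then for $q\ge2$ and $d\ge1$,
\[
\|\check b\|_q\le M_A(d)\,\|b\|_\infty+C\sqrt{q/d}\;\|b\|_1.
\]
\end{lemma}

\begin{proof}
First let $b=1_S$. Remove from $S$ dissociated subsets of size $s=\lfloor d\rfloor+1$ for as long as possible. Each contributes at most $C\sqrt{qs}\le C\sqrt{q/d}\,s$ to the norm. What remains has dimension at most $d$, and contributes at most $M_A(d)$. For general $b$, write $b=\int_0^{\|b\|_\infty}1_{\{b>y\}}\,dy$.
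\end{proof}

\begin{lemma}\label{lower}
$\Lambda_q(A)^2\ge c\,M_A(q/\log 2q)$.
\end{lemma}

\begin{proof}
Let $d=q/\log 2q$, and let $B\subset A$ have dimension at most $d$. If $Y$ is a maximal dissociated subset of $B$, then each element of $B$ is a $\{0,\pm1\}$-combination of $Y$. The Bohr set
\[
\{u:\ |y(u)-1|\le1/(2d)\ \text{ for all }y\in Y\}
\]
has measure at least $(Cd)^{-d}$, and $|\check 1_B|\ge|B|/2$ on it. Hence $\|\check1_B\|_q\ge\frac12|B|(Cd)^{-d/q}\ge c|B|$, whereas $\|1_B\|_2=|B|^{1/2}$.
\end{proof}

\subsection{Entropy}
All random variables take finitely many values. We write $H$ for Shannon entropy, $I$ for mutual information, and $D(\cdot\|\cdot)$ for relative entropy, all with natural logarithms. Recall Gibbs' inequality: $H(X)\le\E\log(1/\nu(X))$ for every probability distribution $\nu$.

\begin{lemma}\label{dual}
Let $X_1,\dots,X_n$ be random elements of $\Gamma$ whose sum is constant. Let $w_i\ge0$ be finitely supported, and positive at the values of $X_i$. Then
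\[
H(X_1,\dots,X_n)+\sum_i\E\log w_i(X_i)\ \le\ \sum_i\log\|\check w_i\|_n .
\]
\end{lemma}

\begin{proof}
Let $y$ be the value of the sum. By Jensen's inequality, the left side is at most
\[
\log\sum_{x_1+\dots+x_n=y}\ \prod_iw_i(x_i)\ \le\ \log\int_G\prod_i|\check w_i|.
\]
Now apply H\"older's inequality.
\end{proof}

We will often use the lemma conditionally on another variable, and then average.

\section{\bf Random relations}\label{rel}

\subsection{The setting}
In this section $A=-A$, $|A|\le m$, $n$ is even, $g\ge1$, and
\begin{equation}\label{slow}
\ell:=\log\Lambda_n(A),\qquad \log\Lambda_{2n}(A)\le\ell+g.
\end{equation}
Since $n$ is even, $\Lambda_n(A)$ is attained at a unit vector $a_0\ge0$. Normalizing $a_0(x)+a_0(-x)$ gives a symmetric unit vector $a\ge a_0/2$. Thus
\[
\mathcal Z:=\sum_{x_1+\dots+x_n=0}\ \prod_ia(x_i)=\|\check a\|_n^n\ \ge\ e^{n(\ell-1)}.
\]
Let $X=(X_1,\dots,X_n)$ be the random solution of $x_1+\dots+x_n=0$ that has probabilities $\mathcal Z^{-1}\prod_ia(x_i)$. It is exchangeable, and
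\begin{equation}\label{gibbs}
H(X)+\sum_i\E\log a(X_i)=\log\mathcal Z\ge n(\ell-1).
\end{equation}
For $J\subset[n]$, write $X_J=(X_i)_{i\in J}$ and $J^c=[n]\setminus J$.

\subsection{Gluing}

\begin{lemma}\label{glue}
Let $J$ be a subset of $[n]$, possibly depending on $X$, with $|J|\le n/2$. Then
\[
H(X_J\mid J)+H(X_J\mid J,X_{J^c})+2\,\E\sum_{i\in J}\log a(X_i)\ \ge\ 2\ell\,\E|J|-6gn.
\]
\end{lemma}

\begin{proof}
Let $X'$ be a copy of $X$ that is conditionally independent of $X$ given $(J,X_J)$. The elements $X_i$ and $-X_i'$, for $i\in J^c$, have sum zero. By Lemma \ref{dual} and \eqref{slow},
\[
H(X_{J^c},X'_{J^c}\mid J)+2\,\E\sum_{i\notin J}\log a(X_i)\le2(n-\E|J|)(\ell+g).
\]
On the other hand,
\begin{align*}
H(X_{J^c},X'_{J^c}\mid J)&\ge H(X,X'\mid J)-H(X_J\mid J,X_{J^c})\\
&=2H(X\mid J)-H(X_J\mid J)-H(X_J\mid J,X_{J^c}).
\end{align*}
Finally, $H(J)\le n$, so \eqref{gibbs} gives
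\[
H(X\mid J)\ge n(\ell-2)-\sum_{i=1}^n\E\log a(X_i).
\]
Combining the three estimates proves the lemma.
\end{proof}

\subsection{Conditioning}
Put
\[
\psi_j=H(X_{\le j}\mid X_{>j}),\qquad h_j=H(X_1\mid X_{>j}),\qquad T_j=jH(X_1)-H(X_{\le j}).
\]
By the chain rule and exchangeability,
\[
\psi_j-\psi_{j-1}=h_j,\qquad T_j-T_{j-1}=I(X_j;X_{<j}),
\]
and both sequences of differences are nonnegative and nondecreasing.

\begin{lemma}\label{profile}
For $1\le j\le n/2$,
\[
2j\ell-6gn+T_j\ \le\ \psi_j\ \le\ 2j\ell+\frac{j^2}{n}\log m.
\]
\end{lemma}

\begin{proof}
The lower bound is Lemma \ref{glue} with $J=[j]$, since $2\,\E\log a(X_1)\le-H(X_1)$.

For the upper bound, note that $\psi_1=0$, and let $2\le j\le n$. Given $X_{>j}$, the sum of $X_1,\dots,X_j$ is constant. Lemma \ref{dual}, with the square root of their common conditional law as the weight, gives
\[
\psi_j\le\tfrac j2h_j+j\ell .
\]
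In terms of $e_j=\psi_j-2j\ell$, this reads $je_{j-1}\le(j-2)e_j$. Hence $e_j/(j(j-1))$ is nondecreasing on $2\le j\le n$. Since $e_n\le n\log m$, we obtain $e_j\le(j^2/n)\log m$.
\end{proof}

\section{\bf Proof of Theorem \ref{TA}}

The left inequality is Lemma \ref{lower}. For the right one we may assume $A=-A$, because $M_{A\cup-A}\le2M_A$.

\subsection{A scale of slow growth}
Put $g=(\log m)^{1/3}$ and $\delta=(\log m)^{2/3}$. Let $n_0$ be the least even integer with $n_0\ge16q\log m$. Since $0\le\log\Lambda_n(A)\le\frac12\log m$ for every $n$, condition \eqref{slow} holds for some $n=2^sn_0$ with $0\le s\le\delta$. We have $\Lambda_q(A)\le e^\ell$ and $n\le qe^{C\delta}$, so it suffices to prove
\begin{equation}\label{goalA}
e^{2\ell}\le e^{C\delta}M_A(ne^{C\delta}).
\end{equation}

Choose an integer $j$ between $n/(8g)$ and $n/(4g)$; then $j\ge2$. Both $gn/j$ and $(j/n)\log m$ are at most $C\delta$. By Lemma \ref{profile} and the monotonicity of $h_j$,
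\begin{equation}\label{two}
h_j\ge\frac{\psi_j}j\ge2\ell-C\delta,\qquad
h_j-\frac{\psi_j}j\le\frac{\psi_{2j}-2\psi_j}j\le C\delta.
\end{equation}

\subsection{A nearly independent relation}
Fix a value $z$ of $X_{>j}$. Let $\nu$ be the conditional law of $X_1$, and put
\[
\omega=H(\nu)-\frac1jH(X_{\le j}\mid X_{>j}=z)\ \ge0,\qquad
\sigma(x)=\log\frac1{\nu(x)}-2\ell .
\]
By \eqref{two}, the average of $\omega$ over $z$ is at most $C\delta$, and the average of $\sum\nu\sigma$ is at least $-C\delta$. For any function $w>0$, Lemma \ref{dual} with the weights $\nu w$ gives
\begin{equation}\label{tilt}
\sum_x\nu(x)\log w(x)-\omega\ \le\ \log\|(\nu w)^\vee\|_j .
\end{equation}

First take $w=e^{\sigma_+/2}$. Then $\nu w$ equals $\nu$ where $\sigma\le0$, and equals $e^{-\ell}\sqrt\nu$ elsewhere. Therefore $\|(\nu w)^\vee\|_j\le2$, and \eqref{tilt} yields $\sum\nu\sigma_+\le2\omega+2$. It follows that the average of $\sum\nu\sigma_-$ is at most $C\delta$. We may thus fix $z$ such that
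\[
\omega+\sum\nu\sigma_-\le C_0\delta,
\]
where $C_0$ is an absolute constant.

\subsection{A subset of small dimension}
Now take $w=e^{-\sigma_-}$, so that $b:=\nu w=\min(\nu,e^{-2\ell})$. By \eqref{tilt} and Lemma \ref{greedy},
\[
e^{-C_0\delta}\ \le\ \|\check b\|_j\ \le\ e^{-2\ell}M_A(d)+C\sqrt{n/d},\qquad d\ge1.
\]
The choice $d=4C^2ne^{2C_0\delta}$ gives \eqref{goalA}. \qed

\section{\bf Proof of Theorem \ref{TB}}

After enlarging $K$, we may assume that $E=-E$ and $0\in E$. Constants may now depend on $K$, $\alpha$ and $\beta$.

\subsection{Independent sums}
Under polynomial growth, a sum of independent elements nearly determines its terms.

\begin{lemma}\label{iid}
There is $C_1=C_1(K,\alpha)\ge1$ such that if $Y_1,Y_2,\dots$ are independent and identically distributed in $E$, then
\[
H(Y_1\mid Y_1+\dots+Y_N)\le C_1\log 2N,\qquad N\ge1.
\]
\end{lemma}

\begin{proof}
Lemma \ref{greedy}, with $d=|B|^{2/(2\alpha+1)}$, shows that
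\[
\|\check1_B\|_N\le C\sqrt N\,|B|^{\theta_0},\qquad \theta_0=1-\frac1{2\alpha+1},
\]
for all finite $B\subset E$ and $N\ge2$. Put $\theta=1-1/(4\alpha)$, so that $\theta>\theta_0$. If $\nu$ is a finitely supported probability on $E$, then $|\{\nu^\theta>y\}|\le y^{-1/\theta}$. Integrating over $0<y<1$, we get
\begin{equation}\label{weak}
\|(\nu^\theta)^\vee\|_N\le C\sqrt N .
\end{equation}

Let $S_N=Y_1+\dots+Y_N$ and $k_N=H(Y_1\mid S_N)$. The sequence $k_N$ is nondecreasing, because $k_N=H(Y_1\mid S_{N+1},Y_{N+1})$. The chain rule gives
\[
H(Y_1,\dots,Y_N\mid S_N)=k_1+\dots+k_N .
\]
Apply Lemma \ref{dual} conditionally on $S_N$, with the weights in \eqref{weak}, where $\nu$ is the conditional law of $Y_1$. The result is
\[
k_1+\dots+k_N\le\theta Nk_N+N\log(C\sqrt N).
\]
Use this with $\rho N$ in place of $N$, where $\rho=\lceil8\alpha\rceil$. The left side is then at least $(\rho-1)Nk_N$, and so
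\[
k_N\le\gamma\,k_{\rho N}+C\log2N,\qquad \gamma:=\frac{\theta}{1-1/\rho}<1 .
\]
Iterate this inequality. Since $k_N\le H(Y_1)<\infty$ for all $N$, we obtain $k_N\le C\sum_{i\ge0}\gamma^i\log(2\rho^iN)$.
\end{proof}

\subsection{Hiding a relation in noise}
Let $\nu$ be a probability distribution on at most $m$ elements of $\Gamma$. Let $U=U_N$ be a sum of $N$ independent samples from $\nu$, and let $X^0$ be one more such sample. They are taken independent of all other variables. Put
\[
\pi(x\mid s)=\P(X^0=x\mid X^0+U=s).
\]

\begin{lemma}\label{noise}
Let $R\ge1$, and suppose that $V=(V_1,\dots,V_j)$ satisfies
\[
\P(V_i=x\mid V_1,\dots,V_{i-1})\le R\,\nu(x)\qquad\text{for all }i\text{ and }x.
\]
Then there is $N\le CR^2j^5\log m$ such that, with
\[
Z=U+\sum_iV_i,\qquad r_i=\E\log\frac{\pi(V_i\mid V_i+U)}{\nu(V_i)},
\]
we have
\[
H(V\mid Z)\ge H(V)-\sum_ir_i-1,\qquad H(V_i\mid Z)\le H(V_i)-r_i+2 .
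\]
\end{lemma}

\begin{proof}
For $S\subset[j]$, let $Z_S=U+\sum_{i\in S}V_i$. We will choose $N$ so that
\begin{equation}\label{add}
\Big|H(Z_S)-H(U)-\sum_{i\in S}r_i\Big|\le1
\end{equation}
for $S=[j]$ and for each $S=[j]\setminus\{i\}$. This suffices, because
\begin{align*}
H(V\mid Z)&=H(V)+H(U)-H(Z),\\
H(V_i\mid Z)&\le H(V_i)+H(Z_{[j]\setminus\{i\}})-H(Z).
\end{align*}

To prove \eqref{add}, add the elements of $S$ in increasing order. A step adds some $V_k$ to $Y+U$, where $Y$ is a sum of earlier terms. In particular,
\[
\P(V_k=x\mid Y)\le R\nu(x),\qquad H(Y)\le j\log m .
\]
There are at most $j^2$ steps in all. It is enough to show that each increases the entropy by $r_k$, with an error of at most $1/j$.

\emph{The choice of $N$.} For a given step, let
\[
G_N=H(Y+U_N)-H(U_N),
\]
which lies in $[0,j\log m]$. Let $P_1$ and $P_0$ be the laws of $Y+U$ and $X^0+Y+U$. Put
\[
\pi_Y(x\mid z)=\frac{\nu(x)P_1(z-x)}{P_0(z)},\qquad
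\xi(x,y,u)=\log\frac{\pi(x\mid x+u)}{\pi_Y(x\mid x+y+u)} .
\]
Write $\E_0$ for expectation at $(X^0,Y,U)$. Then
\[
\E_0\xi=H(X^0\mid X^0+Y+U)-H(X^0\mid X^0+U)=G_N-G_{N+1}.
\]
Given $Y$ and $X^0+U$, the law of $X^0$ is $\pi(\cdot\mid X^0+U)$. Hence $\E_0e^{-\xi}\le1$, and in particular $\E_0\xi\ge0$.

Let $N_0=\lceil100R^2j^5\log m\rceil$. Sum $G_N-G_{N+1}$ over all steps and over $N_0\le N<2N_0$. The total is at most $j^3\log m$. Thus there is an $N$ in this range for which every step has
\[
\E_0\xi\le\epsilon:=(10Rj)^{-2}.
\]

\emph{The error in one step.} The function $\phi=\xi+e^{-\xi}-1$ is nonnegative, and satisfies $\E_0\phi\le\epsilon$ and $|\xi|\le\phi+\sqrt{2\phi}$. So $\E_0|\xi|\le3\sqrt\epsilon$. The law of $(V_k,Y,U)$ is at most $R$ times that of $(X^0,Y,U)$, and therefore
\[
\E|\xi(V_k,Y,U)|\le3R\sqrt\epsilon=0.3/j .
\]

Let $P$ be the law of $V_k+Y+U$. Taking the expectation of $-\log P_0(V_k+Y+U)$, and using the definition of $\pi_Y$, gives
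\[
H(V_k+Y+U)+D(P\|P_0)=H(Y+U)+r_k-\E\,\xi(V_k,Y,U).
\]
It remains to bound $D(P\|P_0)$. Let $\varrho(x,y)=\P(V_k=x\mid Y=y)/\nu(x)$, which is at most $R$. Take independent samples $X^0,\dots,X^N$ from $\nu$, independent of $Y$. If their joint law with $Y$ is multiplied by the density
\[
\frac1{N+1}\sum_{l=0}^N\varrho(X^l,Y),
\]
then the law of $Y+\sum_lX^l$ changes from $P_0$ to $P$. This density has variance at most $R/(N+1)$. Hence $D(P\|P_0)\le R/(N+1)\le0.01/j$, and the total error is less than $1/j$.
\end{proof}

\subsection{The recursion}
Put $g=\beta+1$ and $t=1/(800C_1)$. Let $\lambda(m,n)$ be the supremum of $\log\Lambda_n(A)$ over symmetric sets $A\subset E$ with $0\in A$ and $|A|\le m$. Define
\[
F(m)=\sup\{\lambda(m,n)-\beta\log n:\ n\text{ even},\ n\ge4/t\}.
\]
We will prove that, for all sufficiently large $m$,
\begin{equation}\label{rec}
F(m)\le\max\{1,\ F(\sqrt m)+1+36g/t\}.
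\end{equation}
Since $F(m)\le\frac12\log m$, iteration gives $F(m)\le C+C\log\log m$, and \eqref{main} follows.

Choose $A$ and $n$ such that $\ell=\log\Lambda_n(A)$ satisfies
\[
\ell-\beta\log n\ge F(m)-1.
\]
If $n>m^t$, then Theorem \ref{TA} and \eqref{growth} give, for large $m$,
\[
\ell\le\tfrac\alpha2\log n+C(\log m)^{2/3}\le\beta\log n .
\]
In this case $F(m)\le1$. Assume therefore that $n\le m^t$. Put $\ell'=\lambda(\sqrt m,n)$. To obtain \eqref{rec}, it suffices to prove
\begin{equation}\label{goalB}
\ell-\ell'\le36g/t,
\end{equation}
and we may suppose that $\ell\ge\ell'$.

The definition of $F$ gives $\log\Lambda_{2n}(A)\le F(m)+\beta\log2n\le\ell+g$. Thus \eqref{slow} holds, and we use the relation $X$ of \S\ref{rel}.

\subsection{Selecting coordinates}
Let $j=\lfloor tn\rfloor$, so that $tn/2\le j\le n/4$. By Lemma \ref{profile}, for $i\le j$,
\[
I(X_i;X_{<i})\le\frac{T_{2j}}j\le I_0:=4t\log m+\frac{12g}t .
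\]
Let $\nu_1$ be the law of $X_1$, and put
\[
\iota_i=\log\frac{\P(X_i\mid X_{<i})}{\nu_1(X_i)},\qquad
J=\{i\le j:\ \iota_i\le2I_0+2\}.
\]
Since $\P(\iota_i<-y)\le e^{-y}$, we have $\E(\iota_i)_+\le I_0+1$. By Markov's inequality,
\begin{equation}\label{half}
\E|J|\ge j/2 .
\end{equation}

For $i\le j$, let $V_i=X_i$ if $i\in J$, and $V_i=0$ otherwise. Note that $V_i$ is a function of $X_{\le i}$. The hypothesis of Lemma \ref{noise} therefore holds with
\[
\nu=\tfrac12(\nu_1+\delta_0),\qquad R=2e^{2I_0+2},
\]
where $\delta_0$ is the point mass at $0$. Take $N$, $U$, $Z$ and $r_i$ from that lemma. As $n\le m^t$, we have $\log N\le22t\log m$ for large $m$.

The law of $V_i$ is at most $2\nu$. By Gibbs' inequality and Lemma \ref{iid},
\[
H(V_i)-r_i\le\E\log\frac1{\pi(V_i\mid V_i+U)}\le2H(X^0\mid X^0+U)\le2C_1\log(2N+2).
\]
Hence, by Lemma \ref{noise} and the choice of $t$,
\[
H(V_i\mid Z)\le50C_1t\log m=\tfrac1{16}\log m .
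\]
Write $p_i(x\mid z)=\P(V_i=x\mid Z=z)$. Markov's inequality now gives
\begin{equation}\label{typ}
\P\big(p_i(V_i\mid Z)<m^{-1/4}\big)\le\tfrac14 .
\end{equation}

\subsection{The localized relation}
Let $W=\sum_iV_i$. Let $V'$ be a copy of $V$ that is conditionally independent of $V$ given $(J,W,Z)$. We estimate
\[
\Xi:=H(V,V'\mid J,Z)+\E\sum_{i\in J}\log p_i(V_i\mid Z)
\]
from both sides.

\emph{From below.} The variable $U=Z-W$ is independent of $(V,J)$, and $W$ is determined by $(J,X_{J^c})$. Therefore
\begin{align*}
H(V,V'\mid J,Z)&=H(V\mid J,Z)+H(V\mid J,W)\\
&\ge H(V\mid J,Z)+H(X_J\mid J,X_{J^c}).
\end{align*}
By Lemma \ref{noise}, and because $H(J)\le j$,
\[
H(V\mid J,Z)\ge H(V\mid Z)-j\ge H(X_J\mid J)-\sum_ir_i-2j .
\]
Gibbs' inequality for the distribution $a^2$ gives
\[
H(V_i)\le1-2\,\E\big[1_{\{i\in J\}}\log a(X_i)\big].
\]
Using Lemma \ref{noise} again,
\[
\E\sum_{i\in J}\log p_i(V_i\mid Z)\ge-\sum_iH(V_i\mid Z)\ge2\,\E\sum_{i\in J}\log a(X_i)+\sum_ir_i-3j .
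\]
Add these estimates. The numbers $r_i$ cancel, and Lemma \ref{glue} yields
\begin{equation}\label{below}
\Xi\ge2\ell\,\E|J|-8gn .
\end{equation}

\emph{From above.} Fix $J$ and $Z=z$. The $2|J|\le n$ elements $V_i$ and $-V_i'$, for $i\in J$, have sum zero. Define
\[
w_i(x)=\sqrt{p_i(x\mid z)}\cdot
\begin{cases}1,&p_i(x\mid z)\ge m^{-1/4},\\ e^{\ell'-\ell},&\text{otherwise.}\end{cases}
\]
The first case occurs for at most $m^{1/4}$ points. Together with their negatives and $0$, these make up at most $\sqrt m$ points. Hence
\[
\|\check w_i\|_n\le e^{\ell'}+e^{\ell'-\ell}e^{\ell}=2e^{\ell'}.
\]
Apply Lemma \ref{dual} with the weight $w_i(x)$ for $V_i$ and the weight $w_i(-x)$ for $-V'_i$. Averaging over $J$ and $z$, and using \eqref{typ}, we obtain
\begin{equation}\label{above}
\Xi\le2(\ell'+1)\,\E|J|+2(\ell-\ell')\,\frac j4 .
\end{equation}

By \eqref{half}, \eqref{below} and \eqref{above},
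\[
(\ell-\ell')\,\frac j2\ \le\ 2(\ell-\ell')\Big(\E|J|-\frac j4\Big)\ \le\ 8gn+2j\ \le\ 9gn .
\]
Since $j\ge tn/2$, this is \eqref{goalB}. \qed

\section{\bf Consequences}\label{cons}

\subsection{Two indices}
For an infinite set $E\subset\Gamma$, let
\[
\alpha_E=\limsup_{d\to\infty}\frac{\log M_E(d)}{\log d}\in[1,\infty].
\]
Let $\beta_E$ be the infimum of those $\beta$ for which \eqref{main} holds with some $C$.

\begin{corollary}\label{index}
$\beta_E=\alpha_E/2$.
\end{corollary}

\begin{proof}
Theorem \ref{TB} gives $\beta_E\le\alpha_E/2$. Conversely, assume \eqref{main}, and let $B\subset E$ have $m$ elements and dimension at most $d$. Lemma \ref{lower}, with $q$ of order $d\log2d$, gives
\[
m\le C(d\log2d)^{2\beta}(\log m)^{2C}.
\]
Hence $m\le d^{2\beta+o(1)}$.
\end{proof}

Thus the relation between dimension and moments, known for Walsh characters of bounded order, holds for every spectral set once logarithmic factors are allowed.

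\subsection{Additive energy}
The \emph{energy} of $A$ is the number of solutions of $x_1+x_2=x_3+x_4$ in $A$.

\begin{corollary}\label{energy}
If $|A|=m$ and $A$ has energy $\kappa m^2$, then there is $B\subset A$ with
\[
|B|\ge\kappa/L,\qquad \dim B\le L .
\]
\end{corollary}

\begin{proof}
Let $q=4+\log m$. By H\"older's inequality,
\[
\kappa\le\Lambda_4(A)^4\le\Lambda_q(A)^{2+4/(q-2)}\le e^2\Lambda_q(A)^2 .
\]
Apply Theorem \ref{TA}, and enlarge the constant in $L$.
\end{proof}

\subsection{Large Fourier coefficients}

\begin{corollary}\label{spec}
Let $\mu$ be a probability density on $G$ with $\mu\le e^k$, where $k\ge2$. If $|\hat\mu|\ge\eta$ on a set $A$ of $m$ characters, then there is $B\subset A$ with
\[
|B|\ge\eta^2m/L,\qquad \dim B\le Lk .
\]
\end{corollary}

\begin{proof}
For a suitable unit vector $a$ supported in $A$,
\[
\eta\sqrt m\le\int|\check a|\,\mu\le\Big(\int|\check a|^k\mu\Big)^{1/k}\le e\Lambda_k(A).
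\]
Apply Theorem \ref{TA} as before.
\end{proof}

\begin{remark}\ \\
\textbf{i.} The size of $B$ in Corollary \ref{energy} is optimal up to $m^{o(1)}$. In a dyadic group, let $A$ be the sum of a subgroup $\Gamma_0$ and a set that is independent modulo $\Gamma_0$. Then $\kappa$ is of order $|\Gamma_0|$, and a subset of dimension at most $L$ has at most $L|\Gamma_0|$ elements.

\smallskip\noindent
\textbf{ii.} In the estimates of \cite{SS}, the size of the subset loses a power, greater than one, of $m/\kappa$. They therefore require $\kappa$ to be a sufficiently large power of $m$. The theorem of \cite{BK} allows small powers and gives more structure, but it assumes a nearly minimal eighth moment. Corollary \ref{energy} has content whenever $\kappa\ge m^\tau$ with $\tau>0$, and needs no further hypothesis.

\smallskip\noindent
\textbf{iii.} In the setting of Corollary \ref{spec}, Chang's lemma \cite{Ch} gives $\dim A\le Ck\eta^{-2}$. Bloom's lemma \cite{Bl} gives a subset of size $c\eta m$ and dimension $Ck\eta^{-1}$. Corollary \ref{spec} removes the power of $\eta^{-1}$ from the dimension, at the price of a smaller subset and the factor $L$.
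\end{remark}

\section{\bf Some loose ends}

\subsection{The logarithm}
The proof of Theorem \ref{TB} loses a constant factor each time $m$ is replaced by $\sqrt m$. A complete answer to Question \ref{Q2} would follow if these losses had a bounded product.

\begin{problem}
Does \eqref{growth} imply $\Lambda_q(A)\le Cq^{\alpha/2}$ for all finite $A\subset E$?
\end{problem}

\subsection{The factor $L$}
Some loss in Theorem \ref{TA} is unavoidable. Let $A$ be a random subset of $\mathbb Z_2^n$ of density $2^{-n/3}$. With high probability, $\Lambda_4(A)^4\ge c\,2^{n/3}$. Also, the expected number of $d$-dimensional subspaces that contain $7d$ points of $A$ is at most $2^{-nd/6}$ when $d\le n/6$. So, with high probability, $M_A(d)\le7d$ for all such $d$. Consequently $L$ cannot be replaced by a quantity that is $o(\log m)$.

\begin{problem}
Does Theorem \ref{TA} hold with $L=(\log m)^C$?
\end{problem}

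\subsection{Interpolation}
For fractional Cartesian products, the dimension also determines the Sidon exponent \cite[\S11]{B14}. Our arguments use nonnegative coefficients, and do not address that relation.

\begin{problem}
Does \eqref{growth} imply that $E$ is $p$-Sidon for every $p>2\alpha/(\alpha+1)$?
\end{problem}

\end{document}
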